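# On the Construction of Perfect Hash Families and Universal Families with Polynomial Overhead

Claude

*Autonomous unpublished manuscript*

**Abstract.** An $(n,k)$-perfect hash family is a set of colorings of $n$ elements with $k$ colors such that any $k$ elements receive distinct colors under one of them. An $(n,k,q)$-universal family is a set of colorings with $q$ colors that realizes every pattern on any $k$ elements. These are the standard tools for derandomizing color coding and random separation. Naor, Schulman and Srinivasan [*FOCS (1995)*] constructed perfect hash families and binary universal families whose sizes exceed the probabilistic bounds by a factor $k^{O(\log k)}$. In this paper, we replace this factor by a polynomial. We construct an $(n,k)$-perfect hash family of size $e^k k^{O(1)}\log n$. Furthermore, we construct an $(n,k,q)$-universal family of size $q^k (kq)^{O(1)}\log n$, and in particular an $(n,k)$-universal set of size $2^k k^{O(1)}\log n$. The constructions are deterministic, and their running times are $n$ times the stated sizes. The bounds for perfect hash families and universal sets are optimal up to the degree of the polynomial in $k$.

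## 1 Introduction

Random coloring is one of the basic techniques of Parameterized Complexity. An algorithm colors its input at random, and it succeeds if some hidden set of $k$ elements is colored in a helpful way. In *color coding* [5] the hidden elements must receive $k$ distinct colors, which takes about $e^k$ attempts. In *random separation* [8] and its relatives they must receive a prescribed pattern of $q$ colors, which takes about $q^k$ attempts. Such algorithms are made deterministic by trying every member of a perfect hash family or of a universal family, respectively. A universal family with $q=2$ is called a *universal set*. The probabilistic method gives perfect hash families of size $e^k k^{O(1)}\log n$ and universal sets of size $2^k k^{O(1)}\log n$. For large $n$, these bounds are tight up to factors polynomial in $k$ [12, 15]. The constructions of Naor et al. [20] are larger by a factor $k^{O(\log k)}$, and the algorithms that use them inherit this factor. We refer to the book of Cygan et al. [9, Chapter 5] for background.

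Our starting point is the derandomization that Agrawal, Saurabh and Tale [1] use for contracting a graph to a tree with a few extra edges. They look for a coloring that is compatible with a hidden witness structure, and they find it by extending the scheme of Naor et al. to $q$ colors. The scheme shrinks the universe to $k^2$ elements and cuts it into about $\log k$ blocks that share the hidden set evenly. It then treats each block by exhaustive search and pulls the colorings back. The factor $k^{O(\log k)}$ is lost twice, once in guessing the even cut and once in multiplying the overheads of the blocks. This leads to two questions.

1. Can a perfect hash family of size $e^k k^{O(1)}\log n$ be constructed deterministically, in time essentially linear in its size?
2. Can the same be done for a universal set of size $2^k k^{O(1)}\log n$?

To the best of our knowledge, the factor $k^{O(\log k)}$ has not been improved since 1995, even if time $2^{O(k)}n^{O(1)}$ is allowed. In this paper we answer both questions in the affirmative.

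**Our Problem and Results.** We construct an $(n,k)$-perfect hash family of size $e^k k^{O(1)}\log n$ (Theorem 9) and an $(n,k,q)$-universal family of size $q^k(kq)^{O(1)}\log n$ (Theorem 13). Thus, for color coding and for uniform random separation, determinism multiplies the number of attempts by only $k^{O(1)}\log n$.

We keep the scheme described above and remove its two losses. To avoid multiplying the overheads, we divide the colorings of each block into small bundles, most of which are successful, and combine only a few tuples of bundles. To avoid the even cut, we cut the universe with a pairwise independent hash function. The numbers of hidden elements in the blocks are then known only approximately, and the two problems need different remedies.

- For perfect hashing, we guess these numbers exactly. There are $k^{\Theta(\log k)}$ guesses, but the square roots in Stirling's formula, one for each block, cancel this cost.
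- For universal families there is no such cancellation. We use linear colorings, give each block a seed that is slightly too short, and cover all the deficits with one shared seed.

We make no attempt to optimize the degrees of the polynomials. As in [20], the constructions use exponential preprocessing, which is dominated by the size of the output. They do not cover biased colorings.

**Related Works.** Alon et al. [5] derandomized color coding with families of size $2^{O(k)}\log n$, building on [19, 21]. The scheme of Naor et al. [20] has since been adapted to general restriction problems [4], balanced families [3], separating collections [11] and cover-free families [6]. Burjons and Rossmanith [7] construct universal sets with additional uniformity properties. Heggernes et al. [14] used universal sets for contraction to trees, which is the approach extended in [1].

Several of our ingredients are known. Reusing random bits across a sequence of tests goes back to expander walks [2], and we use it through the hitting sets of Linial et al. [17]. Greedy and potential-based constructions of small families appear in [3, 4, 20]. A cancellation between splitting costs and hashing costs also occurs in data structures that hash one given set, such as RecSplit [10]. Obtaining universal sets from linear codes [16] and hashing with Toeplitz matrices [18] are classical. Our private and shared seeds resemble the local and global parity checks of maximally recoverable codes [13].

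## 2 Preliminaries

In this section, we fix notation and state the two external results that we use. We write $[n]=\{1,\dots,n\}$, and logarithms have base $2$. We assume that $1\le k\le n$ and $n,q\ge2$. A *$k$-set* is a set of size $k$.

**Coloring Families.**

**Definition 1 (Perfect Hash Family).** A family of functions from $[n]$ to $[k]$ is an *$(n,k)$-perfect hash family* if for every $k$-set $S\subseteq[n]$ some member is injective on $S$.

**Definition 2 (Universal Family).** A family of functions from $[n]$ to $[q]$ is an *$(n,k,q)$-universal family* if for every $k$-set $S\subseteq[n]$ and every $\phi:S\to[q]$ some member agrees with $\phi$ on $S$.

**Proposition 1 ([5, 20]; see [9, Chapter 5]).** *In time $k^{O(1)}n\log n$ one can construct $k^{O(1)}\log n$ functions from $[n]$ to $[k^2]$ such that for every $k$-set $S\subseteq[n]$ one of them is injective on $S$.*

**Hitting Sets.** A *test system of density $\mu$* consists of a nonempty finite set $\Omega$ and a list of subsets of $\Omega$, called *tests*, each with at least $\mu|\Omega|$ elements. Algorithms receive it as an incidence table.

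**Proposition 2 ([17]).** *Given positive integers $w,\ell$ and $\varepsilon\in(0,1)$, one can deterministically construct, in time polynomial in $w\ell/\varepsilon$, a subset of $[w]^\ell$ that meets every product $J_1\times\dots\times J_\ell\subseteq[w]^\ell$ with at least $\varepsilon w^\ell$ elements.*

**Matrices.** For a matrix $M$ and a set $S$ of row indices, $M_S$ is the submatrix formed by these rows. An $r\times c$ matrix over $\mathbb Z_q$ has *full rank* if its reduction modulo every prime $p\mid q$ has rank $\min\{r,c\}$. By the Chinese remainder theorem, these reductions can be prescribed independently.

**Observation 1.** *If $M\in\mathbb Z_q^{r\times c}$ has full rank and $r\le c$, then $s\mapsto Ms$ maps $\mathbb Z_q^c$ onto $\mathbb Z_q^r$.*

*Proof.* Otherwise, the quotient of $\mathbb Z_q^r$ by the image has a homomorphism onto $\mathbb Z_p$ for some prime $p\mid q$. This gives a nonzero $x\in\mathbb F_p^r$ with $x^{\mathsf T}M=0$ modulo $p$, a contradiction. ∎

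A random $r\times c$ matrix $R$ over $\mathbb Z_q$ is *spread* if, for every prime $p\mid q$ and every nonzero $x\in\mathbb F_p^r$, the vector $x^{\mathsf T}R$ is uniform in $\mathbb F_p^c$. A *Toeplitz matrix* has entries $R_{ij}=\tau_{j-i}$. There are $q^{r+c-1}$ such matrices of shape $r\times c$.

**Observation 2.** *A uniformly random Toeplitz matrix is spread. If $R$ is spread, then so is any matrix obtained by deleting columns of $R$. So is $DR$, for any fixed $D$ whose rows are independent modulo every prime $p\mid q$.*

*Proof.* Let $i_0$ be the first index with $x_{i_0}\ne0$. For a Toeplitz matrix, the $j$-th entry of $x^{\mathsf T}R$ is $x_{i_0}\tau_{j-i_0}$ plus terms involving only $\tau$'s of smaller index. Hence it is uniform, conditioned on the previous entries. The other statements follow from the definition, since $x\neq0$ implies $x^{\mathsf T}D\ne0$. ∎

**Lemma 3.** *A spread $r\times c$ matrix with $|r-c|\ge3$ has full rank with probability at least $3/4$.*

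*Proof.* Fix a prime $p\mid q$, and let $K$ be the number of $x\in\mathbb F_p^r$ with $x^{\mathsf T}R=0$. Always $K\ge K_0:=p^{\max\{r-c,0\}}$. If the rank modulo $p$ is less than $\min\{r,c\}$, then $K-K_0\ge(p-1)K_0$.

Since $R$ is spread, $\mathbb E[K]=1+(p^r-1)p^{-c}$, and so $\mathbb E[K-K_0]\le\min\{1,p^{r-c}\}$. By Markov's inequality, the rank modulo $p$ is deficient with probability at most $p^{-|r-c|}/(p-1)\le p^{-3}$. The lemma follows from $\sum_{j\ge2}j^{-3}<1/4$. ∎

## 3 Cutting and Recombining the Universe

In this section, we develop the tools common to both constructions. By Proposition 1, it will be enough to work in a universe of size $N=k^2$.

Let $C$ be a large integer constant. Let $\ell$ be the power of two with $C\log k\le\ell<2C\log k$, and let
$$\delta=\Big\lfloor\sqrt{k/(C\ell)}\Big\rfloor .$$
Notice that $2^{O(\ell)}=k^{O(1)}$. We call $k$ *large* if $4\le\ell\le\sqrt k/2$ and $\delta\ge5$. All but finitely many $k$ are large. Outside the proofs of Theorems 9 and 12, we always assume that $k$ is large.

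The constants hidden in expressions of the form $O(k/C)$ are absolute, while all other hidden constants may depend on $C$. We choose $C$ so that each of the finitely many exponents $O(k/C)$ below is at most $k/2$.

**Definition 4 (Profile).** A *profile* is an integer vector $(k_1,\dots,k_\ell)$ with $\sum_i k_i=k$ and $\sum_i(k_i-k/\ell)^2\le k$.

Since $\sqrt k\le k/(2\ell)$, and by the Cauchy–Schwarz inequality, every profile satisfies
$$\sqrt k\le\frac{k}{2\ell}\le k_i\le\frac{2k}{\ell}\quad\text{for all } i,\qquad\qquad\sum_i\Big|k_i-\frac k\ell\Big|\le\sqrt{k\ell}. \tag{1}$$

**Lemma 5.** *In time $k^{O(1)}$ one can construct a family $\mathcal H$ of $O(k^4)$ functions from $[N]$ to $[\ell]$ with the following property. For every $k$-set $S\subseteq[N]$ there is $h\in\mathcal H$ such that $(|S\cap h^{-1}(i)|)_{i\in[\ell]}$ is a profile.*

*Proof.* Let $F$ be the field of characteristic two with $N\le|F|<2N$, and regard $[N]$ as a subset of $F$. Since $\ell$ divides $|F|$, there is a map $\pi:F\to[\ell]$ whose fibers have equal size. Let $\mathcal H$ consist of the functions $x\mapsto\pi(\alpha x+\beta)$, where $\alpha,\beta\in F$.

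For random $\alpha$ and $\beta$, the values of this function are uniform and pairwise independent. Hence $k_i=|S\cap h^{-1}(i)|$ has mean $k/\ell$ and variance at most $k/\ell$. The expectation of $\sum_i(k_i-k/\ell)^2$ is therefore at most $k$, and some $h$ attains this bound. ∎

Next, we bound the cost of guessing a profile to a given precision.

**Lemma 6.** *Let $\gamma$ be an integer with $1\le\gamma\le\sqrt{k/\ell}$, and let $\rho=\sqrt{k/\ell}/\gamma$. One can list, in time $k^{O(1)}$ per vector, at most $(17\rho)^\ell$ integer vectors that include $(\lfloor k_i/\gamma\rfloor)_{i\in[\ell]}$ for every profile $(k_1,\dots,k_\ell)$.*

*Proof.* Let $z_i=\lfloor k_i/\gamma\rfloor-\lfloor k/(\ell\gamma)\rfloor$. Then $|z_i|\le|k_i-k/\ell|/\gamma+1$. By (1), we get $\sum_i|z_i|\le Z:=\lfloor\ell(\rho+1)\rfloor$. We list all integer vectors $z$ that satisfy this bound, and add $\lfloor k/(\ell\gamma)\rfloor$ to each coordinate. As $\rho\ge1$, their number is at most
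$$2^\ell\binom{Z+\ell}{\ell}\le\big(2e(\rho+2)\big)^\ell\le(17\rho)^\ell. \qquad∎$$

The greedy algorithm hits $2^t$ tests of density $\mu$ with $O(t/\mu)$ points. Taking the product of $\ell$ such sets would cost a factor $t^\ell$. The following lemma separates the factor $t$ from the factor $1/\mu$, which will allow us to pay for it only once.

**Lemma 7.** *Consider a test system on $\Omega$ of density $\mu$ with at most $2^t$ tests, where $t\ge1$ is an integer. In time $(2^t|\Omega|/\mu)^{O(1)}$ one can construct a list of $2t$ subsets of $\Omega$, called bundles, each of size at most $4/\mu$, such that every test meets at least $t$ of the bundles.*

*Proof.* We give each test weight $1$ and build the bundles one after another. To build a bundle, we start with the empty set and add a point $\lceil3/\mu\rceil\le4/\mu$ times. Each time, we choose a point that maximizes the total weight of the newly met tests. By averaging, this is at least a $\mu$ fraction of the weight of the tests not yet met by the bundle.

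The tests missed by the finished bundle therefore carry at most a fraction $(1-\mu)^{3/\mu}\le e^{-3}<1/20$ of the total weight. We multiply their weights by $4$, so the total weight grows by a factor of at most $23/20$.

After $2t$ bundles, the total weight is at most $2^t(23/20)^{2t}<4^t$. Hence no test has been missed by $t$ or more bundles. ∎

**Lemma 8.** *For each $i\in[\ell]$, consider a test system on $\Omega_i$ of density $\mu_i$ with at most $2^t$ tests. One can construct a set $\mathcal P\subseteq\Omega_1\times\dots\times\Omega_\ell$ with*
$$|\mathcal P|\le(kt)^{O(1)}\prod_{i\in[\ell]}\frac1{\mu_i}$$
*that meets $T_1\times\dots\times T_\ell$ for every choice of one test $T_i$ from each system. The running time is $(kt)^{O(1)}$ times the sum of this size bound and $\max_i(2^t|\Omega_i|/\mu_i)^{O(1)}$. The last exponent is an absolute constant.*

*Proof.* Apply Lemma 7 to each system, and let $W_{i,1},\dots,W_{i,2t}$ be the bundles of the $i$-th one. Apply Proposition 2 with $w=2t$ and $\varepsilon=2^{-\ell}$. This gives a set $\mathcal J\subseteq[2t]^\ell$ of size $(kt)^{O(1)}$. We output
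$$\mathcal P=\bigcup_{(j_1,\dots,j_\ell)\in\mathcal J}W_{1,j_1}\times\dots\times W_{\ell,j_\ell}.$$
Its size is at most $|\mathcal J|\,4^\ell\prod_i\mu_i^{-1}$, and $4^\ell=k^{O(1)}$.

Given tests $T_1,\dots,T_\ell$, let $J_i=\{j\mid W_{i,j}\cap T_i\ne\emptyset\}$. Each $J_i$ contains at least half of $[2t]$, so $\mathcal J$ meets $J_1\times\dots\times J_\ell$. The corresponding product of bundles contains a point of $T_1\times\dots\times T_\ell$. ∎

## 4 Construction of Perfect Hash Families

In this section, we answer the first question. We guess the profile $(k_1,\dots,k_\ell)$ of the hidden set and reserve $k_i$ colors for the $i$-th block. By Lemma 6, the guess costs a factor $O(\sqrt{k/\ell})$ per block. On the other hand, a random coloring of $k_i$ elements with $k_i$ colors is injective with probability about $\sqrt{k_i}\,e^{-k_i}$, which gains a factor $\Omega(\sqrt{k/\ell})$ per block. Lemma 8 loses only a constant factor per block, so this gain is preserved.

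**Theorem 9.** *One can deterministically construct an $(n,k)$-perfect hash family of size $e^k k^{O(1)}\log n$ in time $e^k k^{O(1)}n\log n$.*

*Proof.* It suffices to construct an $(N,k)$-perfect hash family of size $e^k k^{O(1)}$ in time $e^k k^{O(1)}$, and to compose its members with the functions of Proposition 1. If $k$ is not large, then we take all functions from $[N]$ to $[k]$. Hereafter, $k$ is large. We fix a prime $p$ with $2k^2\le p\le4k^2$.

We first describe the colorings of the blocks for a fixed profile $(k_1,\dots,k_\ell)$. Let $\Omega_i$ be the set of polynomials over $\mathbb F_p$ of degree less than $k_i$. A polynomial $g\in\Omega_i$ defines a function $\bar g:[N]\to[k_i]$ by
$$\bar g(x)=1+\big(g(x)\bmod k_i\big),$$
where $g(x)$ is read as an integer in $\{0,\dots,p-1\}$. For every $k_i$-set $X\subseteq[N]$ we introduce the test $\{g\in\Omega_i\mid\bar g\text{ is injective on }X\}$.

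For a random $g$, the values $g(x)$ with $x\in X$ are independent and uniform. So $\bar g(x)$ takes each value with probability at least $\lfloor p/k_i\rfloor/p\ge(1-k_i/p)/k_i$. Moreover, $(1-k_i/p)^{k_i}\ge1-k_i^2/p\ge1/2$. The system therefore has density
$$\mu_i=\frac{k_i!}{2\,k_i^{k_i}}\ge\sqrt{k_i}\,e^{-k_i},$$
where the inequality follows from $k_i!\ge\sqrt{2\pi k_i}\,(k_i/e)^{k_i}$.

Since $k_i\le2k/(C\log k)$, the quantities $|\Omega_i|=p^{k_i}$ and $1/\mu_i$, and the number of tests, are all $2^{O(k/C)}$. By Lemma 8 and (1), we obtain a set $\mathcal P\subseteq\prod_i\Omega_i$ with
$$|\mathcal P|\le k^{O(1)}\prod_i\frac{e^{k_i}}{\sqrt{k_i}}\le k^{O(1)}\,e^k\Big(\frac{2\ell}{k}\Big)^{\ell/2}. \tag{2}$$

We now define the family. We list all profiles by applying Lemma 6 with $\gamma=1$ and discarding the other vectors. For every profile, every $h\in\mathcal H$, and every $(g_1,\dots,g_\ell)$ in the set $\mathcal P$ of that profile, we include the function
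$$f(x)=k_1+\dots+k_{i-1}+\bar g_i(x),\qquad\text{where } i=h(x).$$

Consider a $k$-set $S\subseteq[N]$. By Lemma 5, there is $h\in\mathcal H$ for which the sizes of the sets $S_i=S\cap h^{-1}(i)$ form a profile. For this profile, $\mathcal P$ contains a tuple in which every $\bar g_i$ is injective on $S_i$. Different blocks use disjoint ranges of colors, so the resulting function $f$ is injective on $S$.

It remains to bound the size and the running time. By Lemma 6 and (2), the number of functions is at most
$$O(k^4)\cdot\Big(17\sqrt{\frac k\ell}\Big)^{\ell}\cdot k^{O(1)}e^k\Big(\frac{2\ell}k\Big)^{\ell/2}=e^k\,(17\sqrt2)^\ell\,k^{O(1)}=e^k k^{O(1)}.$$
We spend time $k^{O(1)}$ per function, and additional time $2^{O(k/C)}k^{O(1)}$ for each of the $2^{O(\log^2k)}$ profiles. By the choice of $C$, the total is $e^k k^{O(1)}$. ∎

## 5 Construction of Universal Families

In this section, we answer the second question. We identify the colors with $\mathbb Z_q$ and use colorings of the form $x\mapsto(Ms)_x$. Here, $M$ is a matrix with $k+3$ columns and $s$ is a *seed*. By Observation 1, these colorings realize every pattern on $S$ whenever $M_S$ has full rank. Hence we need only a short list of matrices.

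An overview of the construction is as follows. We guess each entry $k_i$ of the profile up to an error $\delta$, which takes polynomially many guesses. The $i$-th block receives a private seed whose length $a_i$ is slightly smaller than $k_i$. We do not know the deficits $k_i-a_i$, but we know their sum, and we cover them with a shared seed of about that length. What a block needs from the shared seed is described by a matrix with $O(\delta^2)$ entries. All these descriptions together have $O(\ell\delta^2)=O(k/C)$ entries, so we can afford to enumerate them jointly.

Let $m=\delta+5$ and $\kappa=\lfloor2k/\ell\rfloor$. Since $\delta\ge5$, we have $m\le2\delta$, and hence
$$\ell m^2\le4k/C. \tag{3}$$
An integer vector $a=(a_1,\dots,a_\ell)$ is *admissible* if $1\le a_i\le\kappa$ for all $i$ and $1\le k-\sum_ia_i\le\ell m$. It *fits* a profile if $3\le k_i-a_i\le m-3$ for all $i$.

**Observation 3.** *In time $k^{O(1)}$ one can construct a list $\mathcal A$ of admissible vectors such that every profile is fitted by one of them.*

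*Proof.* Apply Lemma 6 with $\gamma=\delta$. Here $\rho\le2\sqrt C$, so we get at most $(34\sqrt C)^\ell=k^{O(1)}$ vectors. Replace each entry $z$ by $\delta z-3$, and keep the admissible results.

For a given profile, this produces $a_i=\delta\lfloor k_i/\delta\rfloor-3$, so $3\le k_i-a_i\le\delta+2=m-3$. By (1), we have $2\delta\le\sqrt k\le k_i\le\kappa$, and thus $1\le a_i\le\kappa$. Also, $k-\sum_ia_i=\sum_i(k_i-a_i)$ lies between $1$ and $\ell m$. Hence this vector is kept. ∎

We first construct the matrices of the blocks. The matrix $A_i$ will act on the private seed, and $B_i$ will act on $m$ values derived from the shared seed.

**Lemma 10.** *For an admissible vector $a$, in time $q^{O(k/C)}k^{O(1)}$ one can construct $k^{O(1)}$ tuples $(A_i,B_i)_{i\in[\ell]}$, where $A_i\in\mathbb Z_q^{N\times a_i}$ and $B_i\in\mathbb Z_q^{N\times m}$, with the following property. Let $S_1,\dots,S_\ell\subseteq[N]$ be sets whose sizes form a profile fitted by $a$. Then, for one of the tuples, $(A_i)_{S_i}$ and $[A_i\mid B_i]_{S_i}$ have full rank for all $i$.*

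*Proof.* Let $\lambda=\lceil\log N\rceil$ and $d=\kappa\lambda\le6k/C$. We start with a matrix $V\in\mathbb Z_q^{N\times d}$ in which any $\kappa$ rows are independent modulo every prime $p\mid q$.

To obtain $V$ modulo $p$, choose distinct elements $\alpha_1,\dots,\alpha_N$ of the field with $p^\lambda$ elements. Row $x$ is $(1,\alpha_x,\dots,\alpha_x^{\kappa-1})$, with each entry written as a vector in $\mathbb F_p^\lambda$. Any $\kappa$ rows form a Vandermonde matrix over the large field, so they are independent over $\mathbb F_p$. Factoring $q$ and finding these fields by exhaustive search takes time $q^{O(\log k)}$, which is within the bound.

Let $\Omega_i$ be the set of $d\times(a_i+m)$ Toeplitz matrices over $\mathbb Z_q$. For $R\in\Omega_i$, write $VR=[A\mid B]$, where $A$ has $a_i$ columns. For every $X\subseteq[N]$ with $a_i+3\le|X|\le\min\{a_i+m-3,\kappa\}$, we introduce the test
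$$\{R\in\Omega_i\mid A_X\text{ and }[A\mid B]_X\text{ have full rank}\}.$$
For a random $R$, both $[A\mid B]_X=V_XR$ and $A_X$ are spread, by Observation 2. In each of them, the numbers of rows and columns differ by at least $3$. By Lemma 3, the system has density $1/2$.

There are at most $(N+1)^\kappa=2^{O(k/C)}$ tests, and $|\Omega_i|\le q^{d+a_i+m}=q^{O(k/C)}$. Lemma 8 now gives $k^{O(1)}2^\ell=k^{O(1)}$ tuples $(R_1,\dots,R_\ell)$ within the claimed time. We set $[A_i\mid B_i]=VR_i$. Since each $S_i$ defines a test of the $i$-th system, the property follows. ∎

Next, we construct the matrices that distribute the shared seed. A *demand of height $b$* is a block diagonal matrix
$$D=\mathrm{diag}(D_1,\dots,D_\ell)\in\mathbb Z_q^{b\times\ell m}$$
of full rank, in which each $D_i$ has $m$ columns and between $1$ and $m$ rows.

**Lemma 11.** *For $1\le b\le\ell m$, in time $q^{O(k/C)}k^{O(1)}$ one can construct $O(k\log q)$ matrices $Q\in\mathbb Z_q^{\ell m\times(b+3)}$ such that, for every demand $D$ of height $b$, one of the products $DQ$ has full rank.*

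*Proof.* Let $\Omega$ be the set of $\ell m\times(b+3)$ Toeplitz matrices. For every demand $D$ of height $b$, we introduce the test $\{Q\in\Omega\mid DQ\text{ has full rank}\}$. By Observation 2 and Lemma 3, the system has density $3/4$.

By (3), we have $|\Omega|\le q^{2\ell m+2}=q^{O(k/C)}$, and the number of demands is at most $m^\ell q^{\ell m^2}=q^{O(k/C)}$. We apply Lemma 7 with the smallest valid $t$, which is $O(k\log q)$, and output the union of the bundles. ∎

We are now ready to assemble the matrices.

**Theorem 12.** *In time $(kq)^{O(1)}(q^k+n\log n)$ one can deterministically construct $k^{O(1)}\log q\log n$ matrices in $\mathbb Z_q^{n\times(k+3)}$ such that, for every $k$-set $S\subseteq[n]$, one of them, say $M$, has $M_S$ of full rank.*

*Proof.* It suffices to construct $k^{O(1)}\log q$ such matrices with $N$ rows, in time $q^k(kq)^{O(1)}$. Indeed, for each of these matrices and each function $f$ of Proposition 1, we then output the matrix whose row $x$ is row $f(x)$ of the small matrix. If $k$ is not large, then for every $k$-set $S\subseteq[N]$ we take one matrix whose rows in $S$ are distinct unit vectors. Hereafter, $k$ is large.

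We go through all choices of the following four objects:

- a function $h\in\mathcal H$;
- a vector $a\in\mathcal A$, for which we put $b=k-\sum_ia_i$;
- a tuple $(A_i,B_i)_{i\in[\ell]}$ given by Lemma 10 for $a$;
- a matrix $Q$ given by Lemma 11 for $b$.

Cut $Q$ into $\ell$ consecutive groups $Q_1,\dots,Q_\ell$ of $m$ rows each. A seed $s$ consists of private parts $s_i\in\mathbb Z_q^{a_i}$ and a shared part $u\in\mathbb Z_q^{b+3}$, so its total length is $k+3$. We define $M\in\mathbb Z_q^{N\times(k+3)}$ by
$$(Ms)_x=\big(A_is_i+B_iQ_iu\big)_x,\qquad\text{where } i=h(x).$$
The bounds on the number of matrices and on the running time follow from Lemma 5, Observation 3, Lemmas 10 and 11, and the choice of $C$.

Consider a $k$-set $S\subseteq[N]$. Choose $h$ so that the sizes $k_i$ of the sets $S_i=S\cap h^{-1}(i)$ form a profile, and choose $a\in\mathcal A$ that fits this profile. Choose the tuple promised by Lemma 10, and write $\bar A_i=(A_i)_{S_i}$ and $\bar B_i=(B_i)_{S_i}$. Modulo every prime $p\mid q$, the matrix $\bar A_i$ has rank $a_i$, and $[\bar A_i\mid\bar B_i]$ has rank $k_i$.

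We first identify the demand of $S$. Let $b_i=k_i-a_i$, so that $\sum_ib_i=b$ and $3\le b_i\le m$. Choose $L_i\in\mathbb Z_q^{b_i\times k_i}$ whose rows, modulo every prime $p\mid q$, form a basis of the left kernel of $\bar A_i$. Put $D_i=L_i\bar B_i$.

Suppose that $y^{\mathsf T}D_i=0$ modulo a prime $p\mid q$. Then $y^{\mathsf T}L_i$ annihilates both $\bar A_i$ and $\bar B_i$. Since $[\bar A_i\mid\bar B_i]$ has independent rows, $y^{\mathsf T}L_i=0$, and hence $y=0$. Thus $D=\mathrm{diag}(D_1,\dots,D_\ell)$ is a demand of height $b$. It does not depend on $Q$, so by Lemma 11 we can choose $Q$ such that $DQ$ has full rank.

It remains to show that the resulting matrix $M_S$ has full rank. Work modulo a prime $p\mid q$, and suppose that $v^{\mathsf T}M_S=0$. Let $v_i$ be the part of $v$ indexed by $S_i$. The columns belonging to $s_i$ give $v_i^{\mathsf T}\bar A_i=0$, so $v_i^{\mathsf T}=y_i^{\mathsf T}L_i$ for some $y_i\in\mathbb F_p^{b_i}$. With $y=(y_1,\dots,y_\ell)$, the columns belonging to $u$ give
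$$0=\sum_iv_i^{\mathsf T}\bar B_iQ_i=\sum_iy_i^{\mathsf T}D_iQ_i=y^{\mathsf T}DQ.$$
The $b$ rows of $DQ$ are independent. Therefore $y=0$, and so $v=0$. ∎

**Theorem 13.** *One can deterministically construct an $(n,k,q)$-universal family of size $q^k(kq)^{O(1)}\log n$ in time $q^k(kq)^{O(1)}n\log n$. In particular, one can construct an $(n,k)$-universal set of size $2^k k^{O(1)}\log n$ in time $2^k k^{O(1)}n\log n$.*

*Proof.* For every matrix $M$ of Theorem 12 and every $s\in\mathbb Z_q^{k+3}$, we output the coloring $x\mapsto(Ms)_x$. This gives $q^{k+3}k^{O(1)}\log q\log n$ colorings within the claimed time. For every $k$-set $S$, some $M_S$ has full rank. By Observation 1, the colorings obtained from this matrix realize every pattern on $S$. ∎
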